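# The order of the satisfiability transition: energy and backbone of random $k$-SAT formulae

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how a random $k$-CNF formula ceases to be satisfiable. For every $k\ge3$, at clause density $\delta$ above the threshold, an optimal assignment violates $\delta(\log 1/\delta)^{-1+o(1)}$ clauses per variable. For large $k$, the exact order is $\delta/\log(1/\delta)$. The mean density of the backbone is $(\log 1/\delta)^{-1+o(1)}$, so it does not jump at the threshold, contrary to a well-known prediction. The jump exists on a finer scale: the last satisfiable formula of the random process has a linear backbone, acquired within a bounded number of clauses. For $k=2$, the number of violated clauses per variable is $\kappa\delta^3+O(\delta^4)$, with a constant $\kappa>0$.

## 1 Introduction

### 1.1 Motivation and historical context

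One of the main reasons to count satisfiable formulae is to understand the satisfiability phase transition. With this aim, Dovgal, de Panafieu and Ravelomanana [DPR21] enumerated satisfiable 2-CNFs exactly. Dovgal and Nurligareev [DN23] derived complete asymptotic expansions in the dense regime. They also pointed out two settings beyond their method: sparse random structures, and clauses of length $k>2$. This paper studies the transition itself, for sparse formulae and every $k$.

The *location* of the transition is now well studied. Friedgut [Fri99] proved that the transition is sharp, and Ding, Sly and Sun [DSS22] found the threshold for large $k$. Its existence for all $k$ was recently established by Carenini [Car26]; see also [OAI26a, OAI26b, Pan26].

Much less is known about the *order* of the transition, which is described by two quantities. The *energy* is the least number of clauses violated by an assignment. The *backbone* consists of the variables that take the same value in all optimal assignments. Monasson and Zecchina [MZ97] and Monasson, Zecchina, Kirkpatrick, Selman and Troyansky [MZK+99] predicted that the backbone density is continuous at the threshold for $k=2$, and jumps to a positive value for $k\ge3$.

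Rigorous work has mostly concerned related parameters. Bollobás, Borgs, Chayes, Kim and Wilson [BBC+01] introduced the *spine*, which contains the backbone, and proved that it is continuous for $k=2$. Istrate, Boettcher and Percus [IBP05] showed that a version of the spine jumps for $k\ge3$. Achlioptas and Ricci-Tersenghi [AR09] found frozen variables inside individual clusters of solutions.

As for the energy, Coppersmith, Gamarnik, Hajiaghayi and Sorkin [CGHS04] placed it between the orders $\delta^3n/\log(1/\delta)$ and $\delta^3n$ for $k=2$ at density $1+\delta$. The bounds of Achlioptas, Naor and Peres [ANP07] become tight as $k\to\infty$, but do not resolve the neighbourhood of the threshold for fixed $k$. To our knowledge, the critical behaviour of the energy and of the backbone has not been determined for any $k\ge3$.

### 1.2 Notations

A *clause* is a tuple of literals, and a *formula* is a finite list of clauses on $n$ Boolean variables. A *random $j$-clause* consists of $j$ independent uniform literals. The random formula $\mathbb F(n,\alpha)$ consists of a Poisson number, with mean $\alpha n$, of independent random $k$-clauses. If such clauses arrive at rate one, we obtain a process $(F_t)_{t\ge0}$ with $F_{\alpha n}\sim\mathbb F(n,\alpha)$.

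For a formula $H$, let $U_H(\sigma)$ be the number of clauses violated by an assignment $\sigma$. The *energy* is $U(H)=\min_\sigma U_H(\sigma)$, and $\operatorname{Opt}(H)$ is the set of minimizers. The *backbone* and its density are
$$
B(H)=\{\text{literals that are false under every }\sigma\in\operatorname{Opt}(H)\},\qquad \beta(H)=\frac{|B(H)|}{2n}.
$$
We write $A\subseteq B$ if all literals of a clause $A$ belong to a set $B$.

Bayati, Gamarnik and Tetali [BGT13] proved that, for every $k\ge2$, the ratio $U(\mathbb F(n,\alpha))/n$ converges in probability and in mean to a constant $u_k(\alpha)$. We put
$$
\alpha_k=\sup\{\alpha: u_k(\alpha)=0\}.
$$
This is the satisfiability threshold; see Corollary 3.4 for $k\ge3$. One clause changes $U$ by at most one, so $u_k$ is the same in all the usual models of random $k$-SAT.

Positive constants $c,C$ depend only on $k$ and may change from line to line. We write $\mathbb E[X;\mathcal A]$ for $\mathbb E[X\mathbf 1_{\mathcal A}]$, and "whp" for "with probability tending to one as $n\to\infty$".

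### 1.3 Our contribution

**Theorem 1.1.** For every $k\ge3$ and all sufficiently small $\delta>0$,
$$
c\,\frac{\delta}{\log(1/\delta)}\le u_k(\alpha_k+\delta)\le C\,\frac{\delta\,\log\log(1/\delta)}{\log(1/\delta)} .
$$
There is an absolute constant $k_0$ such that, for $k\ge k_0$, the factor $\log\log(1/\delta)$ can be omitted.

**Theorem 1.2.** Let $k\ge3$ and $F\sim\mathbb F(n,\alpha)$. If $\alpha\le\alpha_k$, then $\mathbb E\beta(F)\to0$. If $\alpha=\alpha_k+\delta$ with $\delta>0$ sufficiently small, then
$$
\frac{c}{\log(1/\delta)}\le\liminf_{n\to\infty}\mathbb E\big[\beta(F)^k\big]\le\limsup_{n\to\infty}\mathbb E\beta(F)\le C\,\frac{\log\log(1/\delta)}{\log(1/\delta)} .
$$
For $k\ge k_0$, the factor $\log\log(1/\delta)$ can be omitted.

Thus the predicted jump does not occur as a function of $\alpha$. Moreover, the first and the $k$th moments of $\beta$ are of nearly the same small order, so $\beta$ is not concentrated just above the threshold. The prediction becomes true when we follow the process clause by clause. Let $t_*$ be the first time at which $F_t$ is unsatisfiable.

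**Theorem 1.3.** For every $k\ge3$ and all $\eta,L>0$,
$$
\limsup_{n\to\infty}\mathbb P\big(\beta(F_{t_*-})\le\eta\big)\le C\eta^{k-2},\qquad
\limsup_{n\to\infty}\mathbb P\big(\beta(F_{t_*-L})\ge\eta\big)\le \frac{C}{L\eta^2}.
$$

Finally, we close the gap left in [CGHS04].

**Theorem 1.4.** There is a constant $\kappa>0$ such that $u_2(1+\delta)=\kappa\delta^3+O(\delta^4)$ as $\delta\downarrow0$.

Our key tool is Proposition 3.1: the probability that a given literal is in the backbone, while the energy stays constant over $L$ further clauses, is exponentially small in $L$. Its proof uses no information about the value of $\alpha_k$ or the geometry of solutions, which is why it covers $k=3$.

Several ingredients are classical. Removing a variable and following its shortened clauses is the basic step of the cavity method [MZ02]. Comparisons between short and long clauses go back at least to [Fri99]. The first moment estimates of Lemma 4.3 adapt those of [MMZ05, AR09]. The reduction in Section 6 follows the study of cores by Kim [Kim08], and of MAX-CUT by Gishboliner, Krivelevich and Kronenberg [GKK18].

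### 1.4 Structure of the paper

Section 2 lists the prerequisites. Section 3 is the core of the paper and gives the lower bounds. Section 4 gives the upper bounds and completes the proofs of Theorems 1.1 and 1.2. Sections 5 and 6 prove Theorems 1.3 and 1.4. Open problems are collected in Section 7.

## 2 Energy and random clauses

In this section, we record three elementary facts. Until the end of Section 5, we assume that $k\ge3$ and $0<\alpha\le2^k$. This range is sufficient, since $0<\alpha_k\le2^k\log2$ by classical arguments. We write $F\sim\mathbb F(n,\alpha)$, $u=u_k(\alpha)$ and
$$
d=k2^{k-1},
$$
so that a given literal has $k\alpha/2\le d$ occurrences in $F$ on average. By $G_1,G_2,\ldots$ we denote random $k$-clauses independent of everything else.

**Adding a clause.** If $A\subseteq B(H)$, then $U(H\wedge A)=U(H)+1$. Otherwise, the energy is unchanged, and $\operatorname{Opt}(H\wedge A)$ consists of the elements of $\operatorname{Opt}(H)$ that satisfy $A$. In particular,
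$$
\frac{\partial}{\partial\alpha}\,\frac{\mathbb E\,U(F)}{n}=\mathbb E\big[\beta(F)^k\big],\tag{2.1}
$$
and $u_k$ is non-decreasing and $2^{-k}$-Lipschitz.

**Mecke's formula.** For every non-negative function $g$,
$$
\mathbb E\sum_{A\in F}g(F-A,A)=\alpha n\,\mathbb E\,g(F,G_1).\tag{2.2}
$$

**Stationarity.** Adding a bounded number of random $k$-clauses to $F$, or changing the Poisson mean by $O(1)$, changes the law of $F$ by $o(1)$ in total variation.

## 3 Persistent backbones and lower bounds

The goal of this section is to show that a backbone cannot last long. The *lifetime* $\ell(H)$ of a formula $H$ is the largest $i$ such that some $\sigma\in\operatorname{Opt}(H)$ satisfies $G_1,\ldots,G_i$.

**Proposition 3.1.** There is an integer $K=K(k)$ such that, for all positive integers $n,r$ and all $\alpha\le 2^k$,
$$
\mathbb E\big[\beta(F);\ \ell(F)\ge Kr\big]\le C\left(4^{-r}+\frac{r^22^r}{n}\right).
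$$

By symmetry, the left-hand side equals $\mathbb P(x\in B(F),\ \ell(F)\ge Kr)$ for a fixed literal $x$. We analyse this event by trying to make $x$ true.

### 3.1 The repair procedure

A *state* is a pair $(H,Q)$, where $H$ is a formula and $Q$ is a queue of clauses. Let $A$ be the first clause of $Q$, and let $y$ be the first literal of $A$. There are two moves, and both remove $A$ from $Q$.

- **Add.** Insert $A$ into $H$.
- **Open.** Discard $A$. Delete the literal $y$ from the clauses of $H$. Remove from $H$ all clauses containing $\bar y$, delete $\bar y$ from them, and append them to $Q$.

Thus an opening replaces $H$ by its restriction to $y=\mathsf{False}$, and queues the clauses that would be needed to make $y$ true.

We start from $(F,(x))$ with an opening, and call the result $(H_0,Q_0)$. An opening is *clean* if two conditions hold:

- no clause of $F$ contains the variable of $y$ twice;
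- in the clauses of $F$ that contain a previously opened variable, the variable of $y$ occurs only at the position from which $y$ was taken.

A clean opening queues only clauses of length $k-1\ge2$. A word $w\in\{\mathsf{add},\mathsf{open}\}^r$ determines states $(H_a,Q_a)$, $0\le a\le r$, as long as the queue is non-empty and the openings are clean. For fixed $w$, these states depend on $F$ only.

We now give a rule for choosing the word. Put $\eta=e^{-7d}/2$. Let $S_i(H)$ be the set of assignments in $\operatorname{Opt}(H)$ that satisfy $G_1,\ldots,G_i$. Let $B_i(H)$ be the set of literals that are false on all of $S_i(H)$. These sets increase with $i$, and contain all literals when $i>\ell(H)$. Define
$$
\rho(H)=\max\{i\ge0:|B_i(H)|\le2\eta n\},\qquad R(H)=B_{\rho(H)}(H),
$$
with $\rho(H)=-1$ and $R(H)=\emptyset$ if there is no such $i$.

We call $H$ *fragile at time $i$* if $S_i(H)\ne\emptyset$ and $|B_i(H)|>2\eta n$. Equivalently, $\rho(H)<i\le\ell(H)$.

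**Rule.** If $\rho(H)=-1$, stop. Otherwise, open if $A\subseteq R(H)$, and add if $A\not\subseteq R(H)$.

**Lemma 3.2.** Suppose that $x\in B(F)$ and that the rule is followed. As long as the openings are clean, the queue is non-empty, $\ell(H_0)\ge\ell(F)$, and $\ell(H_{a+1})\ge\rho(H_a)$.

*Proof.* Consider a move from $(H,Q)$ to $(H',Q')$. Neither move can lower the energy. If we add, then some $\sigma\in S_{\rho(H)}(H)$ satisfies $A$. If we open, then every $\sigma\in S_{\rho(H)}(H)$ makes $y$ false. In both cases, $U(H')=U(H)$ and $\ell(H')\ge\rho(H)$. For the initial opening, the same argument applies to $S_{\ell(F)}(F)$, since $x\in B(F)$.

We claim that no element of $\operatorname{Opt}(H)$ ever satisfies all clauses of $Q$; in particular, $Q$ is non-empty. This holds for $(F,(x))$, and an addition preserves it.

Suppose that, after a clean opening, some $\sigma\in\operatorname{Opt}(H')$ satisfies $Q'$. The variable of $y$ occurs neither in $H'$ nor in $Q'$, so we may assume that $\sigma$ makes $y$ true. Then $\sigma$ satisfies $Q$ and every clause of $H$ containing $y$ or $\bar y$. Hence $U_H(\sigma)\le U_{H'}(\sigma)=U(H)$, which contradicts the claim for $(H,Q)$. ∎

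### 3.2 Proof of Proposition 3.1

Put $L=Kr$. We may assume that $r+1\le n/2$, since otherwise the bound is trivial. On the event $\{x\in B(F),\ \ell(F)\ge L\}$, follow the rule for at most $r$ moves after the initial opening. There are three possible outcomes. For each of them, we fix $w\in\{\mathsf{add},\mathsf{open}\}^r$ and bound the probability that this outcome occurs while the moves form a prefix of $w$.

**Case 1: an opening is not clean.** Follow $w$ and, at each opening, reveal the clauses of $F$ that contain the opened variable. The unrevealed clauses form a Poisson process on the clauses avoiding the opened variables. Hence the number of clauses revealed by an opening is conditionally dominated by a Poisson variable with mean $2d$.

Apart from one occurrence of the opened variable per clause, each revealed position takes any given variable with probability at most $2/n$. An unclean opening requires one of these positions to repeat a variable already seen. There are at most $r+1$ openings, so the probability is at most $Cr^2/n$.

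**Case 2: the procedure stops.** Then $\rho(H_a)=-1$ for some $a\le r$. By Lemma 3.2, the intervals $(\rho(H_b),\ell(H_b)]$, $b\le a$, cover $\{0,\ldots,L\}$. So, at every time $i<L$, one of the at most $r+1$ formulae determined by $F$ and $w$ is fragile.

Condition on $F$, and reveal $G_1,G_2,\ldots$ in order. At time $i$, select the first fragile formula $H_b$. With conditional probability at least $\eta^k$, we have $G_{i+1}\subseteq B_i(H_b)$, and then $S_{i+1}(H_b)$ is empty. This can happen at most once to each formula. Therefore the probability of this case is at most
$$
\mathbb P\big(\operatorname{Bin}(L,\eta^k)\le r+1\big)\le2^{r+1}(1-\eta^k/2)^{Kr}\le2\cdot8^{-r},
$$
where we choose $K$ so that $(1-\eta^k/2)^K\le1/16$.

**Case 3: all $r$ moves are made.** Let $q$ be the number of openings in $w$. Let $\Omega_w$ be the event that $w$ can be carried out with clean openings. On $\Omega_w$, the $q+1$ openings queue at least $r$ clauses in total. The exposure used in Case 1 gives
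$$
\mathbb P(\Omega_w)\le\mathbb P\big(\operatorname{Poi}((q+1)d)\ge r\big)\le8^{-r}e^{7(q+1)d}.
$$

For $1\le j\le q$, let $z_j$ be the second literal of the clause discarded at the $j$th opening of $w$. Let $H^{[j]}$ be the formula just before this move. The rule requires that $z_j\in R(H^{[j]})$ for all $j$.

On $\Omega_w$, the variable of $z_j$ is not among the $q+1$ opened variables. Replacing $z_j$ in $F$ by any literal of an unopened variable preserves $\Omega_w$, the opened variables and the positions of the discarded clauses. Condition on $\Omega_w$, on all $G_i$, and on $F$ with $z_1,\ldots,z_q$ erased. Then $z_1,\ldots,z_q$ are independent and uniform on a set of $2(n-q-1)\ge n$ literals.

The clauses holding $z_1,\ldots,z_j$ have already left $H^{[j]}$. So, under this conditioning, $R(H^{[j]})$ is a function of $z_{j+1},\ldots,z_q$ only, and it has at most $2\eta n$ elements. Revealing the literals in the order $z_q,\ldots,z_1$, we see that all the requirements hold with conditional probability at most $(2\eta)^q=e^{-7qd}$. Hence this case has probability at most $e^{7d}8^{-r}$.

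Summing the three bounds over the $2^r$ words completes the proof. ∎

### 3.3 Growth of the energy

**Lemma 3.3.** For every $L\ge1$,
$$
\mathbb E\big[U(F);\ \ell(F)\ge L\big]\le\alpha n\,\mathbb E\big[\beta(F)^k;\ \ell(F)\ge L\big].
$$

*Proof.* Let $\sigma\in\operatorname{Opt}(F)$ satisfy $G_1,\ldots,G_L$, and let $A$ be one of the $U(F)$ clauses that $\sigma$ violates. Then $U(F-A)=U(F)-1$ and $\sigma\in\operatorname{Opt}(F-A)$. Hence $A\subseteq B(F-A)$ and $\ell(F-A)\ge L$. Now apply (2.2). ∎

As a first consequence, we identify $\alpha_k$. This also recovers the existence of the threshold [Car26].

**Corollary 3.4.** The formula $\mathbb F(n,\alpha)$ is whp satisfiable if $\alpha<\alpha_k$, and whp unsatisfiable if $\alpha>\alpha_k$.

*Proof.* The second statement follows from the definition of $\alpha_k$. For the first, put $\psi(L)=\sup_{\alpha\le 2^k}\mathbb E[\beta(F)^k;\ \ell(F)\ge L]$. If $\ell(F)\ge2L$, then none of $G_{L+1},\ldots,G_{2L}$ is contained in $B(F)$. Since $b^{k-1}(1-b^k)^L\le L^{-2/3}$ for $b\in[0,1]$, we get
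$$
\psi(2L)\le L^{-2/3}\sup_{\alpha\le2^k}\mathbb E\big[\beta(F);\ \ell(F)\ge L\big].
$$
Proposition 3.1 with $r=\lfloor\frac13\log_2L\rfloor$ then gives $\psi(L)\le CL^{-5/4}$ for $1\le L\le n$.

Let $T=2^kn$, $1\le j\le n$ and $L=\lceil(n/j)^{9/10}\rceil$. Consider the times $t\le T$ with $j\le U(F_t)<2j$. Those at which one of the next $L$ clauses raises the energy have expected total length at most $jL$. By Lemma 3.3, the others have expected total length at most $T^2\psi(L)/j$. The sum of these two bounds is at most $Cn(j/n)^{1/10}$.

Summing over powers of two, we find that the expected time spent with $1\le U(F_t)\le\varepsilon n$ is at most $C\varepsilon^{1/10}n$. For $\alpha<\alpha_k$, monotonicity of the energy and $u_k(\alpha_k)=0$ now give
$$
(\alpha_k-\alpha)\limsup_n\mathbb P\big(U(F_{\alpha n})\ge1\big)\le C\varepsilon^{1/10}
$$
for every $\varepsilon\in(0,1)$. ∎

**Proposition 3.5.** If $u>0$, then $\liminf_n\mathbb E[\beta(F)^k]\ge c/\log(2/u)$.

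*Proof.* Whp $U(F)\ge un/2$. By Lemma 3.3 and Proposition 3.1,
$$
\limsup_n\mathbb P\big(\ell(F)\ge Kr\big)\le C4^{-r}/u .
$$
This is at most $1/2$ for some $r\le C\log(2/u)$. On the other hand, by stationarity,
$$
\mathbb P\big(\ell(F)<Kr\big)\le\sum_{i<Kr}\mathbb E\big[\beta(F\wedge G_1\wedge\cdots\wedge G_i)^k\big]=Kr\,\mathbb E\big[\beta(F)^k\big]+o(1).\qquad∎
$$

## 4 Upper bounds

In this section, we show that a frequent backbone forces many violated clauses. We first treat all $k\ge3$, and then refine the estimate for large $k$.

### 4.1 Removing a variable

Let $F^{(s)}$ be $F$ together with $s$ independent random $(k-1)$-clauses. For fixed $s$, the facts of Section 2 remain valid for its $k$-clauses, and $U(F^{(s)})/n\to u$. For a bounded statistic $g$ of formulae, put
$$
\langle g\rangle=\sup_{s\ge0}\ \limsup_{n\to\infty}\ \mathbb E\,g(F^{(s)}).
$$
Fix a literal $y$. Up to $o(1)$ in total variation, $F^{(s)}$ has the law of
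$$
H^+=H\wedge\bigwedge_{i=1}^{D'}(y\vee A'_i)\wedge\bigwedge_{i=1}^{D}(\bar y\vee A_i).\tag{4.1}
$$
Here $H$ is a copy of $F^{(s)}$ on the other $n-1$ variables, $A_i$ and $A_i'$ are random $(k-1)$-clauses on these variables, and $D,D'\sim\operatorname{Poi}(k\alpha/2)$. All these objects are independent. We put
$$
H_i=H\wedge A_1'\wedge\cdots\wedge A'_{D'}\wedge A_1\wedge\cdots\wedge A_i .
$$
Given $D'$, the formula $H_i$ is a copy of $F^{(s+D'+i)}$. So, by Fatou's lemma, every bounded $g\ge0$ satisfies
$$
\limsup_n\mathbb E\sum_{i<D}g(H_i)\le d\,\langle g\rangle.\tag{4.2}
$$

**Lemma 4.1.** Let $\eta_0=(2d)^{-1/(k-2)}$. Then $\langle\beta\rangle\le2d\,\langle\mathbf 1_{\beta>\eta_0}\rangle\le C\langle\beta^k\rangle$.

*Proof.* If $y\in B(H^+)$, then $U(H_D)>U(H_0)$, so $A_{i+1}\subseteq B(H_i)$ for some $i<D$. By (4.2),
$$
\langle\beta\rangle\le d\langle\beta^{k-1}\rangle\le\tfrac12\langle\beta\rangle+d\,\langle\mathbf 1_{\beta>\eta_0}\rangle .
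$$
The second inequality of the lemma is Markov's. ∎

### 4.2 Arbitrary clause length

**Proposition 4.2.** If $u=0$, then $\langle\beta\rangle=0$. If $u>0$ is sufficiently small, then
$$
\langle\beta\rangle\le C\,\frac{\log\log(1/u)}{\log(1/u)} .
$$

*Proof.* By Lemma 4.1, it suffices to bound $\pi=\langle\beta^k\rangle$. Suppose that $\pi>0$, and put $m=\lceil3/\pi\rceil$. Choose $s$ and a subsequence of values of $n$ along which $\mathbb E[\beta(H)^k]\ge2\pi/3$ in (4.1).

Adding $m$ random $k$-clauses to $H$ raises its energy by some $X\le m$. By stationarity, $\mathbb EX\ge2-o(1)$, so $\mathbb P(X\ge2)\ge1/m-o(1)$. Deleting one literal from each added clause can only raise the energy further.

Call a literal *stiff* in a formula if every assignment making it true violates at least two clauses more than an optimal one. Considering the event $\{D'=0,\ D=m\}$, we find that $y$ is stiff in $H^+$ with probability at least $p-o(1)$, where
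$$
p=e^{-k\alpha}\frac{(k\alpha/2)^m}{m\cdot m!}.
$$

If all literals of a clause $A$ are stiff in $F^{(s)}-A$, then every optimal assignment of $F^{(s)}$ violates $A$. Hence (2.2) and Jensen's inequality give $u\ge\alpha p^k$. In particular, $u>0$, so $\alpha>\alpha_k$ and $\log(1/u)\le Cm\log m$. Since $\pi\le4/m$, the result follows. ∎

### 4.3 Large clause length

Here $k$ is sufficiently large and $\alpha>\alpha_k$. By the theorem of Achlioptas and Peres [AP04], this implies $\alpha\ge2^k\log2-k$. We compare two effects on the number of distant optimal assignments: one clause lowers its logarithm by $O(1)$ on average, whereas a rise of the energy often makes this logarithm of order $\log(1/u)$.

Distances are Hamming distances. For $\sigma\in\operatorname{Opt}(H)$, call a variable *soft for $\sigma$* if it is flipped in some $\tau$ within distance $n/4$ of $\sigma$ such that $U_H(\tau)\le U(H)+1$.

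**Lemma 4.3.** There is $\varepsilon=\varepsilon(k)>0$ such that, if $u<\varepsilon/2$ and $s$ is fixed, then whp $H=F^{(s)}$ has the following properties.

1. Any two assignments that violate at most $\varepsilon n$ clauses each are at distance at most $n/k^4$ or at least $n/3$.
2. For every $\sigma\in\operatorname{Opt}(H)$, fewer than $n/k^4$ variables are soft.

*Proof.* (1) Let $h$ be the entropy function. The expected number of pairs of solutions of $F$ at distance $\xi n$ has exponential rate
$$
\log2+h(\xi)-\alpha2^{-k}\big(2-(1-\xi)^k\big)\le h(\xi)-\big(1-(1-\xi)^k\big)\log2+2k2^{-k}.
$$
The right-hand side is negative on $[k^{-4},1/3]$, as we check in three ranges.

- For $\xi\le1/k$, use $1-(1-\xi)^k\ge k\xi/2$ and $h(\xi)\le\xi(1+4\log k)$.
- For $1/k\le\xi\le k^{-1/2}$, use $(1-\xi)^k\le1/e$ and $h(\xi)\le h(k^{-1/2})$.
- For larger $\xi$, use $(1-\xi)^k\le e^{-\sqrt k}$ and $h(1/3)<\log2$.

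By continuity of the Poisson rate function, the rate remains negative if $2\varepsilon n$ violated clauses are allowed and $\varepsilon$ is small.

(2) Take $\varepsilon\le k^{-5}$. Suppose that $U(H)+1\le\varepsilon n$, that (1) holds, and that (2) fails for $\sigma$. By (1), each $\tau$ in the definition of softness flips at most $n/k^4$ variables. So some union $X$ of such flip sets has size $\xi n$ with $k^{-4}\le\xi\le2k^{-4}$. We introduce two statistics of $F$.

- $Y$ counts the clauses with exactly one position in $X$, this position being true and all others false under $\sigma$.
- $Z$ counts the positions in $X$ of those clauses that $\sigma$ satisfies, that have at least two positions in $X$, and whose positions outside $X$ are false under $\sigma$.

Let $v\in X$, take one of the chosen assignments $\tau$ that flips $v$, and flip $v$ back. This repairs every clause counted by $Y$ that contains $v$. A clause of $F$ that it breaks contains $v$, and is either violated by $\sigma$ or involved in $Z$. The net gain is at most one, since $U_H(\tau)\le U(H)+1$. Summing over $v$, we get
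$$
Y\le Z+|X|+k\varepsilon n+O(1)\le Z+3|X|.
$$
Hence $Y\le k|X|/5$ or $Z\ge k|X|/10$.

Now fix $\sigma$ and $X$. The variable $Y$ is Poisson with mean $\alpha2^{-k}k|X|(1-\xi)^{k-1}\ge k|X|/2$, so $\mathbb P(Y\le k|X|/5)\le e^{-k|X|/10}$. Among the clauses involved in $Z$, those with $i$ positions in $X$ have expected number at most $n(2k\xi)^i$. Therefore
$$
\log\mathbb Ee^Z\le n\sum_{i\ge2}(2ek\xi)^i\le|X|,
$$
and $\mathbb P(Z\ge k|X|/10)\le e^{|X|-k|X|/10}$.

There are at most $(ek^4)^{|X|}$ sets $X$ of a given size. So, for fixed $\sigma$, one of these two events holds for some $X$ with probability at most $e^{-n/(20k^3)}$. Both events are independent of the clauses violated by $\sigma$. Finally, for small $\varepsilon$, the expected number of $\sigma$ with $U_F(\sigma)\le\varepsilon n$ is at most $e^{2k2^{-k}n}$. The product of the last two bounds tends to zero. ∎

Assume now that $0<u<\min(\varepsilon/2,1/4)$, and put $M=u^{-1/2}$. For a set $S$ of assignments, let $N(S)$ be the largest number of its elements at pairwise distances greater than $n/4$. Define
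$$
\Psi(S)=\log\min\{1+N(S),M\},\qquad
\Lambda(H,A)=\Psi\big(\operatorname{Opt}(H)\big)-\Psi\big(\{\sigma\in\operatorname{Opt}(H):\sigma\text{ satisfies }A\}\big).
$$
Let $\lambda(H)$ be the average of $\Lambda(H,z)$ over all literals $z$. All these quantities lie in $[0,\log M]$.

**Lemma 4.4.** We have $\langle\lambda\rangle\le C$, where $C$ does not depend on $u$.

*Proof.* First, in any formula, at most a fraction $7/16$ of the literals $z$ have $\Lambda(H,z)>\log32$. This is clear if $N(\operatorname{Opt}(H))=1$. Otherwise, take a largest family of distant optimal assignments, and let $p_v$ be the proportion of its members in which $v$ is true. Comparing two independent members gives $\sum_v2p_v(1-p_v)\ge n/8$. So at least $n/8$ variables have $1/32\le p_v\le31/32$. Both literals of such a variable, and at least one literal of any other, have $\Lambda\le\log32$.

Since $\Lambda(H,A)\le\min_{z\in A}\Lambda(H,z)$, a random $(k-1)$-clause $A$ satisfies
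$$
\mathbb E_A\Lambda(H,A)\le\log32+(7/16)^{k-2}\lambda(H).\tag{4.3}
$$

Next, use (4.1), and split $\operatorname{Opt}(H^+)$ into $S^0$ and $S^1$ according to whether $y$ is false or true. If $S^0$ is empty, then $\Lambda(H^+,y)=0$. Otherwise, after forgetting the variable of $y$, we have $S^0=\operatorname{Opt}(H_0)$, and $S^1$ contains all elements of $\operatorname{Opt}(H_0)$ that satisfy $A_1,\ldots,A_D$. By Lemma 4.3(1) applied to $H$, forgetting one variable whp changes none of the relevant values of $N$. As $N$ is subadditive, whp
$$
\Lambda(H^+,y)\le\log2+\max\{\Psi(S^0)-\Psi(S^1),0\}\le\log2+\sum_{i<D}\Lambda(H_i,A_{i+1}).
$$
By (4.2) and (4.3), $\langle\lambda\rangle\le\log2+d\log32+d(7/16)^{k-2}\langle\lambda\rangle$. For large $k$, the last coefficient is below $1/2$. ∎

**Proposition 4.5.** For large $k$ and sufficiently small $u>0$, we have $\langle\beta\rangle\le C/\log(1/u)$.

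*Proof.* Let $H=F^{(s)}$, $H'=H\wedge G_1$ and $N'=N(\operatorname{Opt}(H'))$. Let $\mathcal I$ be the event $G_1\subseteq B(H)$. Considering $\mathcal I$ and its complement separately, we see that
$$
\Psi(\operatorname{Opt}(H'))\ge\Psi(\operatorname{Opt}(H))-\Lambda(H,G_1)+\mathbf 1_{\mathcal I,\,N'\ge M}\log M .
$$
By stationarity, the two values of $\Psi$ have the same mean up to $o(1)$. So Lemma 4.4 gives
$$
\mathbb P(\mathcal I,\ N'\ge M)\le C/\log M+o(1).\tag{4.4}
$$

Call a clause of $H'$ *pinned* if, for some $\sigma\in\operatorname{Opt}(H')$, it is violated by all optimal assignments within distance $n/4$ of $\sigma$. A largest family of distant optimal assignments has a member within distance $n/4$ of each such $\sigma$. Hence there are at most $N'U(H')$ pinned clauses. By (2.2),
$$
\mathbb P(G_1\text{ is pinned},\ N'<M)\le Mu/\alpha+o(1).\tag{4.5}
$$

Choose $\sigma\in\operatorname{Opt}(H)$ as a function of $H$. Suppose that $\mathcal I$ holds and that no variable of $G_1$ is soft for $\sigma$. Then $\sigma\in\operatorname{Opt}(H')$, and every $\tau\in\operatorname{Opt}(H')$ satisfies $U_H(\tau)\le U(H)+1$. Therefore $G_1$ is pinned. By Lemma 4.3(2), (4.4) and (4.5),
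$$
(\eta_0-k^{-4})^k\,\langle\mathbf 1_{\beta>\eta_0}\rangle\le \frac{C}{\log(1/u)}+\frac{\sqrt u}{\alpha}.
$$
Since $\eta_0\to1/2$ as $k\to\infty$, Lemma 4.1 completes the proof. ∎

### 4.4 Proofs of Theorems 1.1 and 1.2

By (2.1), Proposition 3.5 and Fatou's lemma, the Lipschitz function $u_k$ satisfies $u_k'\log(2/u_k)\ge c$ almost everywhere on $(\alpha_k,2^k)$. Integrating up to $\alpha=\alpha_k+\delta$, we obtain
$$
u\log(2e/u)\ge c\delta.
$$
Also $u\le\delta$. Hence $u\ge c\delta/\log(1/\delta)$, and $\log(1/u)\sim\log(1/\delta)$ as $\delta\downarrow0$.

Theorem 1.2 now follows from Propositions 3.5, 4.2 and 4.5. Integrating its upper bounds by means of (2.1) gives the upper bounds of Theorem 1.1. ∎

## 5 The last satisfiable formula

In this section, we prove Theorem 1.3. Errors are now summed over a time of order $n$, so we remove two variables at once, which keeps each error of order $1/n$. Put $T=2^kn$, so that whp $t_*<T$. Let $\beta_*(H)=\beta(H)$ if $H$ is satisfiable, and $\beta_*(H)=0$ otherwise.

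**Lemma 5.1.** We have $\int_0^T\mathbb E[\beta_*(F_t)^2]\,dt\le C$.

*Proof.* Fix literals $x_1,x_2$ of distinct variables. Up to $O(1/n)$, the integrand is the probability that $F_t$ is satisfiable and $x_1,x_2\in B(F_t)$. At a further cost of $O(1/n)$, we discard the clauses that have two or more positions on these variables.

Let $F'_t$ be the restriction of $F_t$ to $x_1=x_2=\mathsf{False}$. Let $W_j$ be the list of the clauses of $F_T$ containing $\bar x_j$, with $\bar x_j$ deleted. The process $F'$ and the lists $W_1,W_2$ are independent. Each list has the law of $(A_1,\ldots,A_D)$, where the $A_i$ are random $(k-1)$-clauses and $D$ is Poisson with mean at most $d$.

On the event in question, $F'_t$ is satisfiable, while $F'_t\wedge W_1$ and $F'_t\wedge W_2$ are not. Its probability is therefore at most $\mathbb E[q_t^2]$, where
$$
q_t=\sum_{i\ge0}\mathbb P(D>i)\,\mathbb E\big[\beta_*(F'_{t,i})^{k-1}\,\big|\,F'_t\big],\qquad F'_{t,i}=F'_t\wedge A_1\wedge\cdots\wedge A_i .
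$$
Since $2(k-1)\ge k$, the Cauchy–Schwarz inequality gives
$$
\mathbb E[q_t^2]\le d\sum_{i\ge0}\mathbb P(D>i)\,\mathbb E\big[\beta_*(F'_{t,i})^k\big].
$$
The process $F'_{t,i}$ becomes unsatisfiable at rate at least $(1-2/n)^k\beta_*(F'_{t,i})^k$, and it does so at most once. So $\int_0^T\mathbb E[\beta_*(F'_{t,i})^k]\,dt\le2$ for large $n$. Consequently, $\int_0^T\mathbb E[q_t^2]\,dt\le2d^2$. ∎

*Proof of Theorem 1.3.* The process $F_t$ becomes unsatisfiable at rate $\beta_*(F_t)^k$. Hence
$$
\mathbb P\big(t_*\le T,\ \beta(F_{t_*-})\le\eta\big)=\int_0^T\mathbb E\big[\beta_*(F_t)^k;\ \beta_*(F_t)\le\eta\big]dt\le C\eta^{k-2}.
$$
Before $t_*$, the backbone can only grow. So, if $L\le t_*\le T$, which holds whp, then $L\,\beta(F_{t_*-L})^2\le\int_0^T\beta_*(F_t)^2dt$. Markov's inequality gives the second bound. ∎

## 6 2-SAT formulae

In this section, we prove Theorem 1.4 by reducing the formula to a cubic kernel.

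Given a multiset of literals of even size, a uniform perfect matching of its elements defines a random 2-CNF, which we call its *pairing*. Removing two elements and matching their former partners preserves uniformity, and changes the energy by at most two. So, if two multisets differ in $j$ elements, the mean energies of their pairings differ by $O(j)$.

For even $m$, let $f(m)$ be the mean energy of the pairing on $m$ variables, each with two positive occurrences and one negative occurrence.

**Lemma 6.1.** Fix a small $\delta>0$, and let $m=2\lfloor4\delta^3n\rfloor$. For large $n$,
$$
\mathbb E\,U\big(\mathbb F(n,1+\delta)\big)=f(m)+O(\delta^4n),
$$
with an absolute implied constant.

*Proof.* Put $\alpha=1+\delta$. A literal is *pure* if its negation does not occur. Perform $h$ rounds, each deleting all clauses that contain a pure literal. This preserves the energy. Rematching the surviving occurrences does not affect the deletions. So, given its multiset of literals, the remaining formula is a uniform pairing.

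Recall that a clause $a\vee b$ gives the implications $\bar a\to b$ and $\bar b\to a$. By induction, it survives $h$ rounds exactly when implication walks of length $h$ start from both $a$ and $b$. This is a local condition, and the implication digraph is locally a Galton–Watson tree with $\operatorname{Poi}(\alpha)$ offspring.

Let $\theta=1-e^{-\alpha\theta}$ be the survival probability of this tree, and put $\mu=\alpha\theta=2\delta+O(\delta^2)$. Let first $n\to\infty$ and then $h\to\infty$. For $i,j\ge1$, the proportion of variables left with $i$ positive and $j$ negative occurrences tends to
$$
e^{-2\mu}\frac{\mu^{i+j}}{i!\,j!},
$$
and the number of surviving pure occurrences divided by $n$ tends to zero. The convergence holds in $L^1$, also with the weights $i+j$, since the original degrees have bounded second moments.

Fix $h$ large in terms of $\delta$. Up to expected errors $O(\delta^4n)$, there are $8\delta^3n$ variables of types $(1,2)$ and $(2,1)$, and all other occurrences belong to variables of type $(1,1)$.

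Eliminate each variable $v$ of type $(1,1)$: replace $v\vee a$ and $\bar v\vee b$ by $a\vee b$, or delete the clause $v\vee\bar v$. This preserves both the energy and the uniformity of the pairing. After negating some variables, the remaining multiset differs from the one defining $f(m)$ in $O(\delta^4n)$ elements on average. ∎

*Proof of Theorem 1.4.* As $n$ grows, $m$ takes all large even values. By Lemma 6.1, every limit point of $f(m)/m$ is within $O(\delta)$ of $u_2(1+\delta)/(8\delta^3)$. Since $\delta$ is arbitrary, $f(m)/m$ converges. Writing its limit as $\kappa/8$, we obtain $u_2(1+\delta)=\kappa\delta^3+O(\delta^4)$.

By [CGHS04], $u_2(1+\delta)\ge c\delta^3/\log(1/\delta)$ for small $\delta$. This excludes $\kappa=0$. ∎

## 7 Discussion and open problems

For $3\le k<k_0$, our bounds differ by a factor $\log\log(1/\delta)$. We expect the lower bound to be the true order. The argument of Section 4.3 needs separated clusters of nearly optimal assignments, and we cannot establish these for small $k$.

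For large $k$, it is natural to ask whether $u_k(\alpha_k+\delta)\log(1/\delta)/\delta$ converges. The cavity method [MZ02] suggests that the limit is the absolute value of the slope, at the threshold, of the exponential growth rate of the number of clusters. For $k=2$, we have no closed form for $\kappa$.

Finally, the assumption $k\ge3$ enters Proposition 3.1 only through the second literal of a queued clause. It would be interesting to adapt the repair procedure to mixtures of 2-clauses and 3-clauses, where the order of the transition is expected to change [MZK+99], and to graph colouring.

## References

- [ANP07] D. Achlioptas, A. Naor, Y. Peres. On the maximum satisfiability of random formulas. *J. ACM* 54 (2007).
- [AP04] D. Achlioptas, Y. Peres. The threshold for random $k$-SAT is $2^k\log2-O(k)$. *J. Amer. Math. Soc.* 17 (2004).
- [AR09] D. Achlioptas, F. Ricci-Tersenghi. Random formulas have frozen variables. *SIAM J. Comput.* 39 (2009).
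- [BBC+01] B. Bollobás, C. Borgs, J. T. Chayes, J. H. Kim, D. B. Wilson. The scaling window of the 2-SAT transition. *Random Structures Algorithms* 18 (2001).
- [BGT13] M. Bayati, D. Gamarnik, P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. *Ann. Probab.* 41 (2013).
- [Car26] G. Carenini. A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC report TR26-229 (2026).
- [CGHS04] D. Coppersmith, D. Gamarnik, M. Hajiaghayi, G. B. Sorkin. Random MAX SAT, random MAX CUT, and their phase transitions. *Random Structures Algorithms* 24 (2004).
- [DN23] S. Dovgal, K. Nurligareev. Asymptotics for graphically divergent series: dense digraphs and 2-SAT formulae. arXiv:2310.05282.
- [DPR21] S. Dovgal, É. de Panafieu, V. Ravelomanana. Exact enumeration of satisfiable 2-SAT formulae. arXiv:2108.08067.
- [DSS22] J. Ding, A. Sly, N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. of Math.* 196 (2022).
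- [Fri99] E. Friedgut. Sharp thresholds of graph properties, and the $k$-SAT problem. *J. Amer. Math. Soc.* 12 (1999).
- [GKK18] L. Gishboliner, M. Krivelevich, G. Kronenberg. On MAXCUT in strictly supercritical random graphs, and coloring of random graphs and random tournaments. *Random Structures Algorithms* 52 (2018).
- [IBP05] G. Istrate, S. Boettcher, A. G. Percus. Spines of random constraint satisfaction problems: definition and connection with computational complexity. *Ann. Math. Artif. Intell.* 44 (2005).
- [Kim08] J. H. Kim. Finding cores of random 2-SAT formulae via Poisson cloning. Preprint (2008).
- [MMZ05] M. Mézard, T. Mora, R. Zecchina. Clustering of solutions in the random satisfiability problem. *Phys. Rev. Lett.* 94 (2005).
- [MZ97] R. Monasson, R. Zecchina. Statistical mechanics of the random $K$-satisfiability model. *Phys. Rev. E* 56 (1997).
- [MZ02] M. Mézard, R. Zecchina. Random $K$-satisfiability problem: from an analytic solution to an efficient algorithm. *Phys. Rev. E* 66 (2002).
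- [MZK+99] R. Monasson, R. Zecchina, S. Kirkpatrick, B. Selman, L. Troyansky. Determining computational complexity from characteristic 'phase transitions'. *Nature* 400 (1999).
- [OAI26a] OpenAI. A limiting satisfiability threshold for every fixed clause size. Preprint (2026).
- [OAI26b] OpenAI. Linear variance of the random 3-SAT hitting time. Preprint (2026).
- [Pan26] D. Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature Mézard–Parisi formula. arXiv:2611.35973.
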